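\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[The Bernstein problem for minimal foliations]
{The Bernstein problem for minimal foliations of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 15$ we construct a foliation of $\R^n$ by smooth, properly
embedded, area minimizing hypersurfaces, none of which is a graph. Hence not
every minimal foliation of Euclidean space is obtained by translating an entire
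solution of the minimal surface equation. The leaves come from Plateau problems
whose solutions are made to blow up along the cylinder over Cartan's cubic cone
in $\R^{14}$. The blow-up is controlled by one-sided barriers and by the
compactness of minimizing boundaries.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{minimal foliation} of $\R^n$ is a codimension one foliation of all of
$\R^n$ whose leaves are smooth minimal hypersurfaces. As in \cite{Solomon} and
\cite{MPR2}, the foliation charts are only required to be continuous. The
vertical translates of an entire minimal graph form such a foliation, so the
problem of describing all minimal foliations extends the Bernstein problem.

This problem was taken up by B.~Solomon \cite{Solomon} in 1986. The unit normal
field of a minimal foliation is a calibration, so the leaves minimize area. They
are therefore parallel hyperplanes if $n\leq 7$, by \cite{Simons}. For $n\geq 9$
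there are the foliations by translates of the entire graphs of E.~Bombieri,
E.~De~Giorgi and E.~Giusti \cite{BDG} and of L.~Simon \cite{SimonEntire}. The
foliations of R.~Hardt and L.~Simon \cite{HS} do not qualify, because one of
their leaves is a singular cone. Recently J.~E.~Sampaio and E.~C.~da~Silva
\cite{SdS} have shown that every foliation of $\R^n$ by hypersurfaces of
constant mean curvature is minimal, as conjectured by W.~Meeks, J.~P\'erez and
A.~Ros \cite{MPR}. This reduces the classification of those foliations to the
minimal case as well.

To our knowledge, every minimal foliation of $\R^n$ found so far consists of the
translates of an entire graph, and it has remained open whether there are
others. We show that there are.

\begin{theorem}[Minimal foliations without graphical leaves]\label{thm:main}
There is a foliation of $\R^{15}$ by smooth, connected, properly embedded, area
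minimizing hypersurfaces with the following property. If $\Sigma$ is any leaf,
$\nu$ is its unit normal, and $w\in\R^{15}\setminus\{0\}$, then $\nu\cdot w$
takes both signs on $\Sigma$. Consequently, for every $n\geq 15$ there is a
minimal foliation of $\R^n$ in which no leaf is a graph over a subset of a
hyperplane.
\end{theorem}

\noindent The second statement follows from the first by taking the product with
$\R^{n-15}$. The leaves are real analytic and the foliation has bi-Lipschitz
charts. We do not study higher transverse regularity, and we do not decide the
question in dimensions $8\leq n\leq 14$.

Our construction has some resemblance to M.~Eichmair's solution of the Plateau problem for
marginally outer trapped surfaces \cite{Eichmair}, which builds on the analysis
of Jang's equation by R.~Schoen and S.-T.~Yau \cite{SY}. There, one-sided
barriers drive maximal solutions of a prescribed mean curvature equation to
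$\pm\infty$, so that their graphs approach a vertical cylinder. No curvature
estimates are needed, since the graphs are almost minimizing, and this suffices
to take limits of them and of their vertical translates. We force a blow-up of
the same kind for flat initial data, where Jang's equation is the minimal
surface equation. The capillarity term of \cite{Eichmair} is then unnecessary,
and extremal solutions of a Plateau problem are analogous to the Perron solutions. A
further difference is that our interest lies in the surfaces just before they
become cylindrical, and that we allow them to overhang.

Here is the mechanism. Write $z=(x,y)\in\R^{14}\times\R$ and $r=|x|$. Cartan's
cone $\CC\subset\R^{14}$ is the zero set of a function $F$ that is homogeneous
of degree four and has minimal level sets. A minimizing hypersurface close to
$\CC\times\R$ with the symmetries of $\CC$ is approximately of the form
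$\{F(x)=\eps h(r,y)\}$, where $h_{rr}+6h_r/r+h_{yy}=0$. Our leaves are modelled
on
\begin{equation}\label{eq:ansatz}
F(x)=\eps\,\big(y^3-\tfrac37r^2y+y+t\big),\qquad t\in\R .
\end{equation}
The right side has degree less than four, so it is a small perturbation at all
large scales. It has positive derivative along the axis $\{r=0\}$. For this
reason every leaf crosses the singular set of $\CC\times\R$ as a steep but
smooth minimal graph. Away from the axis its $y$-derivative changes sign, so the
leaves overhang. It remains to realize (\ref{eq:ansatz}) by exact solutions and
to rule out gaps between them. Both steps rest on a uniqueness theorem for the
Plateau problem.

Several of our tools are adapted from earlier work. Minimizers with prescribed
behavior at infinity near a cone with an isolated singularity were constructed
by C.~Chan \cite{Chan}. Homogeneous functions with minimal level sets underlie
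\cite{BDG} and \cite{SimonEntire}. Polynomial Jacobi fields on $\CC\times\R^k$
appear in \cite{SimonCyl}. G.~Sz\'ekelyhidi \cite{Sz1,Sz2} and N.~Edelen and
G.~Sz\'ekelyhidi \cite{ES} used barriers built from Hardt--Simon leaves to
prevent concentration along the axis, together with three-annulus lemmas. In
\cite{Sz2} polynomial Jacobi fields are used to produce isolated singularities.
Our improvement of flatness follows the pattern of \cite{Savin}.

In Section \ref{sec:cone} we construct $F$ and the barriers, and derive the
linear equation. Section \ref{sec:blowup} analyzes the blow-up near the axis and
at large scales. In Section \ref{sec:plateau} we solve the Plateau problems and
prove Theorem \ref{thm:main}. The facts (A1)--(A5) from geometric measure theory
that we use are stated in Appendix \ref{sec:gmt}. Appendix \ref{sec:dim}
comments on the dimension.

\section{The Cartan cone, one-sided barriers, and harmonic
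approximation}\label{sec:cone}

Let $e$ be the unit vector in the $y$-direction and $B_s\subset\R^{15}$ the open
ball of radius $s$ about the origin. A \emph{minimizer} in an open set is the
boundary $\Sigma=\partial E$ of a set of least perimeter there. It is
\emph{entire} if the open set is $\R^{15}$. Two minimizers are \emph{nested} if
one of the two sets contains the other. We write $f\asymp g$ if $f/g$ lies
between two positive constants. We pass to subsequences without relabeling.

Identify $\R^{14}$ with the trace-free Hermitian $3\times3$ quaternionic
matrices. The group $G=\mathrm{Sp}(3)$ acts irreducibly by conjugation. A
multiple of $\tr x^3$ has the form $P=r^3\sin3\theta$ with $|\theta|\leq\pi/6$,
and the orbits are the sets on which $r$ and $\theta$ are constant. For
$|\theta|<\pi/6$ the orbits in $S^{13}$ are Cartan's isoparametric hypersurfaces
\cite{Cartan}. They have unit normal $\partial_\theta$ and principal curvatures
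$-\tan(\theta+j\pi/3)$, $j=0,\pm1$, each of multiplicity four. With
$\tau=\tan3\theta$,
\begin{equation}\label{eq:tan}
\sum_j\tan(\theta+j\pi/3)=3\tau,\qquad
\sum_j\tan^2(\theta+j\pi/3)=9\tau^2+6 .
\end{equation}
Let $\CC=\{P=0\}$. This cone is area minimizing \cite{Lawson}. We let $G$ act
trivially on $y$, and \emph{invariant} will mean $G$-invariant.

We regard the function $F$ of the next lemma also as a function on $\R^{15}$. If
$S$ is its level set through a given point with $r>0$, we put
\[
\LL\varphi=\Delta_S\varphi-2\,\nabla^S\log|\nabla F|\cdot\nabla^S\varphi .
\]

\begin{lemma}[The function $F$]\label{lem:F}
There is an odd invariant function $F$ on $\R^{14}$, homogeneous of degree four,
increasing in $\theta$, and of class $C^{2,1/4}_{\mathrm{loc}}$ away from the
origin, such that
\begin{enumerate}
\item $\{F=0\}=\CC$ and $|\nabla F|\asymp r^3$;
\item the level sets of $F$ are minimal, and their second fundamental forms
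satisfy $r^2|A|^2\leq24$;
\item $\LL r^{1/2}\geq2r^{-3/2}$, and on $\CC\times\R$ we have
$\LL h=h_{rr}+6h_r/r+h_{yy}$ for $h=h(r,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{\theta>0\}$ consider the unit field
$N=\sin\psi\,\partial_r+\cos\psi\,r^{-1}\partial_\theta$, where
$\psi=\psi(\theta)$, and put $\eta=\tau\cot\psi$. By (\ref{eq:tan}), $N$ is
divergence free if and only if $\psi'=13-12\eta$, that is,
\begin{equation}\label{eq:ode}
3(1+\tau^2)\,\tau\eta_\tau=\eta(4\eta-3)(3\eta-1)+\tau^2(15\eta-13).
\end{equation}
In the variable $\sigma=\tau^{-2}$ this reads
\[
-6(1+\sigma)\sigma\eta_\sigma=\sigma\eta(4\eta-3)(3\eta-1)+15\eta-13 .
\]
This is a Briot--Bouquet equation with exponent $-5/2$. It has a solution that
is analytic near $\sigma=0$, with $\eta=13/15$ and $\eta_\sigma<0$ at
$\sigma=0$. The right side of (\ref{eq:ode}) is negative for $\eta=3/4$ and
positive for $\eta=13/15$. Hence the solution stays in $(3/4,13/15)$ as $\tau$
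decreases to $0$.

For $\tau\leq1$ the positive function $\xi=\eta-3/4$ satisfies
$\tau\xi_\tau\geq\frac54\xi-C\tau^2$. Integrating $(\tau^{-5/4}\xi)_\tau$ from
$\tau$ to $1$ gives $\xi=O(\tau^{5/4})$. The equation then gives
$\xi_\tau=O(\tau^{1/4})$ and $\xi_{\tau\tau}=O(\tau^{-3/4})$. Define
\[
F=r^4f(\theta),\qquad
f(\theta)=\sin3\theta\,\exp\int_0^\theta\frac{4\xi}{\tau}\,d\theta ,
\]
and extend $f$ to an odd function. As $\theta\searrow0$ we have $f'\to3$,
$f''\to0$ and $f'''=O(\theta^{-3/4})$. So $F$ is $C^{2,1/4}$ across $\CC$. Near
$\theta=\pi/6$ the integral is an analytic function of $\sigma=r^6/P^2-1$,
because $d\theta/\tau=-d\sigma/(6+6\sigma)$. So $F$ is analytic there. Since
$f'/f=4\cot\psi$, we have $\nabla F=|\nabla F|N$. This proves (1) and the
minimality of the level sets.

The principal curvatures of a level set, multiplied by $r$, are
$(1-\psi')\sin\psi$ and, each with multiplicity four,
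$\sin\psi-\cos\psi\tan(\theta+j\pi/3)$. By (\ref{eq:tan}),
\[
r^2|A|^2=24\cos^2\psi+\big(144(1-\eta)^2+12-24\eta+36\eta^2\big)\sin^2\psi .
\]
The bracket is convex in $\eta$. It equals $93/4$ at $\eta=3/4$ and $104/5$ at
$\eta=13/15$. This proves (2).

Finally, $|\nabla^Sr|=\cos\psi$ and $|\nabla F|=4F/(r\sin\psi)$, so that
\[
\LL r^\gamma=\gamma r^{\gamma-2}\big(13+(\gamma-2\psi')\cos^2\psi\big).
\]
Now (3) follows from $\psi'\leq4$ and from $|\nabla F|=3r^3$ on $\CC$.
\end{proof}

The field $N$ calibrates the level sets of $F$. They are therefore entire
minimizers, and $r$ is unbounded on each of them. We call $h(r,y)$
\emph{harmonic} if it is harmonic as a function on $\R^7\times\R$ that is radial
in the first factor. Such a function is smooth in $(r^2,y)$ and satisfies
$\LL h=0$ on $\CC\times\R$. Up to a factor there is one homogeneous harmonic
polynomial of each degree. The cubic one is
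\[
Q=y^3-\tfrac37r^2y,\qquad\text{with }\sup_{B_1}|Q|=1 .
\]

Put $\MM(\zeta,X)=\tr X-X(\zeta,\zeta)/|\zeta|^2$. On a minimal hypersurface
$\Sigma$ with normal $\nu$ we have
$\Delta_\Sigma\varphi=\MM(\nu,\nabla^2\varphi)$. Since
$\MM(\nabla F,\nabla^2F)=0$, for $|\zeta|\leq|\nabla F|/2$ we get
\begin{equation}\label{eq:expand}
\begin{split}
\MM(\nabla F-\zeta,\nabla^2F-X)={}&-\tr_SX+2\nabla^S\log|\nabla F|\cdot\zeta\\
&+O\big(r^{-4}|\zeta|^2+r^{-3}|\zeta||X|\big).
\end{split}
\end{equation}
In the next three lemmas $l_i$ is an affine function of $y$ with slope $b_i$.

\begin{lemma}[One-sided barriers]\label{lem:barrier}
Let $\eps_i\searrow0$, $|b_i|\leq\eps_i^{7/8}$, $K>0$ and $z_i\to z$. Let
$\varphi$ be $C^2$ near $z$, and put $w_i=l_i+\eps_i(\varphi-Kr^{1/2})$. Let
$\Sigma_i$ be a minimizer in $B(z_i,d_i)$, where
$(d_i+r(z_i))\,\eps_i^{-2/7}\to\infty$. If the maximum of $F-w_i$ on $\Sigma_i$
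is attained at $z_i$, then $r(z)>0$ and $\LL(\varphi-Kr^{1/2})(z)\geq0$.
\end{lemma}

\begin{proof}
Put $\rho_i=\eps_i^{2/7}$ and $r_i=r(z_i)$. Note that $b_i=o(\rho_i^3)$.

Suppose that $r_i/\rho_i$ is bounded along a subsequence. Translate vertically
by $-y(z_i)$, dilate by $1/\rho_i$, and divide $F-w_i$ by $\rho_i^4$. Up to
constants, the contributions of $l_i$ and $\varphi$ tend to zero. In the limit
we obtain a non-empty entire minimizer on which $F+Kr^{1/2}$ is bounded above.
Then $F$ has a finite supremum $c$ on it, and $r$ is bounded along a maximizing
sequence. A further limit of vertical translates is an entire minimizer that
lies in $\{F\leq c\}$, meets $\{F=c\}$, and obeys the same upper bound. Since
$\{F>c\}$ is connected, (A3) shows that it equals $\{F=c\}$. This is impossible,
because $r$ is unbounded on $\{F=c\}$.

Hence $r_i/\rho_i\to\infty$. At $z_i$ we have
$|\nabla w_i|\leq|b_i|+C\eps_ir_i^{-1/2}=o(r_i^3)$ and
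$|\nabla^2w_i|\leq C\eps_ir_i^{-3/2}$. So a regular level set of $F-w_i$ touches
$\Sigma_i$ at $z_i$. By (A2) this is a regular point, and
$\Delta_{\Sigma_i}(F-w_i)\leq0$ there. We use (\ref{eq:expand}), $\LL l_i=0$,
and $b_i^2=o(\eps_i\rho_i^{5/2})$ to find
\[
\LL(\varphi-Kr^{1/2})(z_i)\geq-o(r_i^{-3/2}).
\]
As $\LL\varphi=O(1/r)$, Lemma \ref{lem:F}(3) shows that $r(z)>0$. Now let
$i\to\infty$.
\end{proof}

\noindent The reflection $x\mapsto-x$ gives the corresponding statement for
minima.

\begin{lemma}[Gradient estimate]\label{lem:gradient}
Let $z_i\in\Sigma_i$ and $r_i=r(z_i)>0$, where $\Sigma_i$ is a minimizer in
$B(z_i,r_i/2)$. Suppose that $|F-l_i|\leq\omega_i$ on $\Sigma_i$ and that
$\omega_i+|b_i|r_i=o(r_i^4)$. Then $z_i$ is a regular point for large $i$, and
\[
|\nabla^{\Sigma_i}(F-l_i)|(z_i)\leq C\big(\omega_i/r_i+b_i^2/r_i^3\big).
\]
\end{lemma}

\begin{proof}
We may assume that $r_i=1$, $y(z_i)=0$ and $z_i\to z$. Every limit of $\Sigma_i$
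lies in a level set of $F$. By (A1) the convergence is smooth near $z$. Let
$v=F-l_i$. The normal of $\Sigma_i$ is parallel to
$\nabla F-b_ie-\nabla^{\Sigma_i}v$, and $\nabla^{\Sigma_i}v\to0$. Since $F$ does
not depend on $y$, (\ref{eq:expand}) gives
\begin{equation}\label{eq:linear}
\Delta_{\Sigma_i}v=\big(2\nabla^S\log|\nabla F|+o(1)\big)\cdot
\nabla^{\Sigma_i}v+O(b_i^2).
\end{equation}
The claim follows from interior $W^{2,p}$ estimates, see \S9.5 of \cite{GT}.
\end{proof}

\begin{lemma}[Harmonic approximation]\label{lem:harmonic}
Let $\Sigma_i$ be invariant minimizers in $B_1$ that meet a fixed compact
subset. Suppose that $|F-l_i|\leq\eps_i$ on $\Sigma_i$, where
$\eps_i\searrow0$, $l_i(0)\to0$ and $|b_i|\leq\eps_i^{7/8}$. Then
$\Sigma_i\to\CC\times\R$ in $B_1$. Along a subsequence there is a harmonic
function $h$ with $|h|\leq1$ such that
\[
\sup_{\Sigma_i\cap B_s}\big|(F-l_i)/\eps_i-h\big|\to0\quad\text{for all }s<1 .
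\]
Away from the axis this convergence holds locally in $C^1$.
\end{lemma}

\begin{proof}
By (A1), $\Sigma_i\to\CC\times\R$, smoothly away from the axis. There
(\ref{eq:linear}) holds, and $b_i^2=o(\eps_i)$. So $(F-l_i)/\eps_i$ converges in
$C^1_{\mathrm{loc}}$ to an invariant solution $h(r,y)$ of $\LL h=0$ with
$|h|\leq1$. A line in $\R^8$ is removable for bounded harmonic functions, so $h$
is harmonic.

Suppose that $(F-l_i)/\eps_i-h\geq3\kappa>0$ at points of $\Sigma_i$ that
converge to $(0,y_0)\in B_1$. Choose
$Z=\{r\leq\rho,\ |y-y_0|\leq d\}\subset B_1$ with $\rho^{1/2}\leq\kappa$ and
$\rho^{-3/2}>2/d^2$. The function
\[
(F-l_i)/\eps_i-h-2(y-y_0)^2/d^2+r^{1/2}
\]
is at most $\kappa+o(1)$ along every sequence in $\Sigma_i\cap Z$ that
approaches $\partial Z$. So its maximum points on $\Sigma_i\cap Z$ converge to
an interior point of $Z$, which lies on $\CC\times\R$. By Lemma
\ref{lem:barrier} we have $r>0$ and $0\leq4/d^2-2r^{-3/2}$ at that point, a
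contradiction. The lower bound is proved in the same way.
\end{proof}

For $\eps_i\searrow0$ and a continuous function $h(r,y)$ we write
\[
\Sigma_i\approx\eps_ih
\]
in a ball, or in $\R^{15}$, if $\Sigma_i\to\CC\times\R$ and
$F/\eps_i-h\to0$ locally uniformly along $\Sigma_i$.

\begin{remark}\label{rem:squeeze}
Let $\Sigma_i\approx\eps_ih$. Passing to complements we may assume that
$E_i\to\{F<0\}$. For $\kappa>0$ and large $i$ we then have, on any given compact
set,
\[
\{F<\eps_i(h-\kappa)\}\subset E_i\subset\{F<\eps_i(h+\kappa)\}.
\]
Indeed, a point of the first set can be joined to a fixed compact subset of
$\{F<0\}$ without meeting $\Sigma_i$. First decrease $\theta$ to $-\pi/6$, and
then increase $r$ along a short path of fixed length. The second inclusion is
symmetric.
\end{remark}

\section{The blow-up near the axis and at large scales}\label{sec:blowup}

We first show that a simple zero of $h$ on the axis produces a smooth minimal
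graph. Fix $c_0>0$ such that $|F|\leq1/8$ on $\{r\leq2c_0\}$.

\begin{lemma}[Crossing the axis]\label{lem:crossing}
Let $\Sigma_i$ be invariant minimizers with $\Sigma_i\approx b_iy$ in $B_1$,
where $b_i\searrow0$. For large $i$, the set
$\Sigma_i\cap\{r<c_0b_i^{1/4},\ |y|\leq1/2\}$ is the graph $y=u_i(x)$ of a
smooth solution of the minimal surface equation, with $|u_i|\leq1/4$. For every
$c>0$,
\begin{equation}\label{eq:slope}
|b_i\nabla u_i-\nabla F|=o(|\nabla F|)\quad\text{uniformly on }
\{cb_i^{1/4}\leq r<c_0b_i^{1/4}\}.
\end{equation}
\end{lemma}

\begin{proof}
There are constants $\lambda,\eps_*\in(0,1/4)$ and $C$ with the following
property. Let $\Sigma$ be an invariant minimizer in $B_1$ on which
$|F-l|\leq\eps\leq\eps_*$, where $l(y)$ is affine, $|l(0)|\leq\eps_*$ and
$|l'|\leq\eps^{7/8}$. Then
\begin{equation}\label{eq:improve}
|F-\tilde l|\leq\lambda^{9/8}\eps\quad\text{on }\Sigma\cap B_\lambda
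\end{equation}
for an affine $\tilde l(y)$ whose coefficients differ from those of $l$ by at
most $C\eps$. This follows by contradiction from Lemma \ref{lem:harmonic}, since
a harmonic function with $|h|\leq1$ satisfies
$|h-h(0)-h_y(0)y|\leq C\lambda^2$ on $B_\lambda$.

We drop the index $i$. Let $s_j=\lambda^j/4$. Choose $\vartheta=\vartheta_i\to0$
so slowly that $|F-by|\leq\vartheta bs_0^{9/8}$ on $\Sigma\cap B_{3/4}$ and
$\vartheta^7\geq2^8b^{1/32}$. Fix $|y_0|\leq1/2$. We claim that, as long as
$s_j^4\geq b/\eps_*$, there are affine functions $l_j$ with
\[
|F-l_j|\leq\vartheta bs_j^{9/8}\ \text{ on }\Sigma\cap B((0,y_0),s_j),\qquad
|l_j(y_0)|\leq b,\qquad|l_j'-b|\leq C\vartheta b .
\]
Start with $l_0=by$, and apply (\ref{eq:improve}) after dilating by $1/s_j$
about $(0,y_0)$, with $\eps=\vartheta bs_j^{-23/8}$. The rescaled slope is at
most $2b/s_j^3$. This is at most $\eps^{7/8}$ provided that
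$2^8b\leq\vartheta^7s_j^{31/8}$, which holds because $s_j\geq b^{1/4}$. In each
step $l_j(y_0)$ and $l_j'$ change by at most $C\vartheta bs_j^{1/8}$, and these
changes are summable. The claim follows.

Let $z\in\Sigma\cap B_{1/2}$ with $cb^{1/4}\leq r(z)\leq2c_0b^{1/4}$. Take
$y_0=y(z)$ and the last admissible $j$ with $s_j\geq2r(z)$. Then
$s_j\leq C(c)\,r(z)$, and Lemma \ref{lem:gradient} shows that $z$ is regular and
that $|\nabla^\Sigma(F-by)|(z)=o(b)$. With the orientation of Remark
\ref{rem:squeeze}, the outer normal of $E$ at $z$ is therefore a positive
multiple of
\begin{equation}\label{eq:normal}
\nabla F-be+o(b).
\end{equation}

On $\{r\leq2c_0b^{1/4}\}$ we have $|F|\leq b/8$. Hence the part of $\Sigma$ in
this region with $|y|\leq1/2$ lies in $\{|y|\leq1/4\}$, and it separates
$\{y=-1/2\}$ from $\{y=1/2\}$. By (\ref{eq:normal}), every vertical segment over
the annulus $\{cb^{1/4}\leq r\leq2c_0b^{1/4}\}$ meets it exactly once, and
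transversally. So it is a smooth graph over this annulus, and (\ref{eq:slope})
holds.

Let $u$ solve the minimal surface equation on the ball $\{r<c_0b^{1/4}\}$ with
the boundary values of this graph, see Theorem 16.11 in \cite{GT}. Suppose that
$y-u(x)$ had a non-zero maximum or minimum on the part of $\Sigma$ over this
ball. By (A2) and the Hopf maximum principle, $\Sigma$ would contain a
non-trivial vertical translate of the graph of $u$. This contradicts the
boundary values. So this part of $\Sigma$ is the graph of $u$.
\end{proof}

We now turn to large scales. For a minimizer $\Sigma$ put
\[
m(s)=\sup_{\Sigma\cap B_s}|F|,
\]
with $m(s)=0$ if $\Sigma\cap B_s=\emptyset$. We write $m_i,m',\ldots$ for the
functions belonging to $\Sigma_i,\Sigma',\ldots$. These functions are monotone
and continuous from the left. If $\Sigma_i\to\Sigma$, then $m_i\to m$ at the
interior points of continuity of $m$.

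\begin{lemma}[Three balls]\label{lem:three}
For every sufficiently large $\Lambda$ there is $\eps_1>0$ such that the
following holds for $\gamma\in\{5/2,7/2\}$. If $\Sigma$ is an invariant
minimizer in $B_s$ with $0<m(s)\leq\eps_1s^4$ and
$m(s)\leq\Lambda^\gamma m(s/\Lambda)$, then
$m(s/\Lambda)\leq\Lambda^\gamma m(s/\Lambda^2)$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:harmonic} yields a harmonic $h$ on $B_1$ with
$|h|\leq1$ such that $M_j=\sup_{B_{\Lambda^{-j}}}|h|$ satisfy
$M_1\geq\Lambda^{-\gamma}$ and $M_2\leq\Lambda^{-\gamma}M_1$. Comparing $h$ with
its Taylor polynomial of degree $k=\gamma-1/2$, we find
\[
M_1\leq C\Lambda^k(M_2+\Lambda^{-2k-2})+C\Lambda^{-k-1}
\leq C\Lambda^{-1/2}M_1 .
\]
This is false for large $\Lambda$.
\end{proof}

Fix such a $\Lambda\geq16$, so large that
$\sup_{B_1}|p|<\Lambda^{7/2}\sup_{B_{1/\Lambda}}|p|$ for all non-zero harmonic
polynomials $p$ of degree at most three. Fix $\delta\in(0,1/10)$ so that every
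such polynomial with $|p-(Q+y)|\leq\delta$ on $B_2$ has $p_y>0$ on the whole
axis, and has its coefficients of $Q$ and $y$ in $(0.95,1.05)$.

\begin{definition}\label{def:model}
An invariant minimizer $\Sigma$ in $B_R$, $2\leq R\leq\infty$, is a
\emph{central leaf of amplitude} $a\in(0,1]$ if
\begin{gather}
|F-a(Q+y)|\leq\delta a\ \text{ on }\Sigma\cap B_2,\qquad
m(s)\geq a\ \text{ for }s>1,\label{eq:model1}\\
\Lambda^{-7}(s'/s)^{5/2}\leq\frac{m(s')}{m(s)}\leq\Lambda^7(s'/s)^{7/2}
\quad\text{for }1<s\leq s'\leq R.\label{eq:model2}
\end{gather}
An invariant minimizer $\Sigma'$ in $B_R$ is a \emph{companion of $\Sigma$
beyond} $s_0\geq2$ if the two are nested and $m/2\leq m'\leq2m$ on $(s_0,R)$.
\end{definition}

\noindent These conditions are preserved under convergence, as long as $a$ stays
away from zero and $s_0$ stays bounded.

\begin{lemma}[Limits of companions]\label{lem:limits}
Let $\Sigma_i$ be central leaves of amplitude $a_i$ in $B_{R_i}$, with
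companions $\Sigma_i'$ beyond $s_i$, where $s_i/R_i\to0$. Suppose that
$a_i\to0$ or $s_i\to\infty$. Put $\mu_i=m_i(s_i)/s_i^4$. Along a subsequence,
\[
s_i^{-1}\Sigma_i\approx\mu_ip\quad\text{and}\quad
s_i^{-1}\Sigma_i'\approx\mu_i(p+\beta)\quad\text{in }\R^{15},
\]
where $p$ is a harmonic polynomial and $\beta\in\R$. If $s_i$ is bounded, then
$p_y>0$ on the axis. If $s_i\to\infty$, then $p=\pm Q$, and moreover
\begin{enumerate}
\item $\beta\neq0$ if $\Sigma_i'$ is not a companion beyond any number smaller
than $s_i$;
\item $\beta=0$ if $\Sigma_i'$ is a companion beyond some $s_i'=o(s_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:model1}) and (\ref{eq:model2}), $\mu_i\leq Ca_is_i^{-1/2}\to0$. Apply
Lemma \ref{lem:harmonic} on larger and larger balls. It gives entire harmonic
functions $p$ and $p'$ of growth $O(|z|^{7/2})$, with $\sup_{B_1}|p|=1$. They
are polynomials of degree at most three. Since the surfaces are nested, $p'-p$
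has a sign. By Liouville's theorem it is a constant $\beta$.

If $s_i$ is bounded, the claim follows from (\ref{eq:model1}) and the choice of
$\delta$. If $s_i\to\infty$, then (\ref{eq:model2}) gives $p=O(|z|^{5/2})$ at
the origin, so $p=\pm Q$. In this case
$m_i'(ss_i)/m_i(ss_i)\to1+|\beta|s^{-3}$, locally uniformly in $s>0$. This
implies (1) and (2).
\end{proof}

\section{The Plateau problem for the leaves}\label{sec:plateau}

For $\eps>0$ and $|\alpha|,|t|\leq1/4$ let $h=Q+\alpha y+t$. We denote by
$\mathcal P(\eps,\alpha,t)$ the Plateau problem (A4) in $B_1$ with data
$D=\partial B_1\cap\{F<\eps h\}$ and boundary
$\Gamma=\partial B_1\cap\{F=\eps h\}$.

Since $|h|\geq1/2$ at the poles $\pm e$, we have $r^4\geq c\eps$ on $\Gamma$.
Hence both $\eps\nabla h$ and the radial component $4F$ of $\nabla F$ are
$o(|\nabla F|)$ on $\Gamma$ as $\eps\to0$. So for small $\eps$ the level sets of
$F$ are almost orthogonal to $\partial B_1$ along $\Gamma$. Moreover $\Gamma$ is
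a submanifold, with uniform $C^{2,1/4}$ bounds at scale $r$ near each of its
points. The largest and the smallest solution of $\mathcal P(\eps,\alpha,t)$ are
invariant.

\begin{lemma}[Forced blow-up]\label{lem:forced}
Let $\Sigma_i$ solve $\mathcal P(\eps_i,\alpha_i,t_i)$, where
$\eps_i\searrow0$, $\alpha_i\to\alpha$ and $t_i\to t$. Then $E_i\to\{F<0\}$ and
$\Sigma_i\approx\eps_i(Q+\alpha y+t)$, uniformly on $\bar B_1$.
\end{lemma}

\begin{proof}
The function $F$ takes both signs on $\Gamma_i$, and its non-zero level sets are
smooth, connected, unbounded and minimal. By (A2) and the Hopf maximum
principle, the extrema of $F$ on $\bar\Sigma_i$ are attained on $\Gamma_i$. So
$F=O(\eps_i)$ on $\Sigma_i$, and $E_i\to\{F<0\}$.

Let $K>0$ and $h=Q+\alpha y+t$. Suppose that the maximum of
$F/\eps_i-h+Kr^{1/2}$ on $\bar\Sigma_i$ is attained at $z_i\notin\Gamma_i$ for
infinitely many $i$. With $d_i=\dist(z_i,\Gamma_i)$ we have
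$d_i+r(z_i)\geq c\eps_i^{1/4}$. Lemma \ref{lem:barrier} gives a point of
$\CC\times\R$ where $0\leq\LL(h-Kr^{1/2})<0$, which is absurd. Hence
$F/\eps_i-h\leq K+o(1)$ on $\Sigma_i$. The lower bound is symmetric, and $K$ is
arbitrary.
\end{proof}

\noindent The inclusions of Remark \ref{rem:squeeze} then hold on all of $B_1$,
for the same reason as before.

\begin{theorem}[Regularity and uniqueness]\label{thm:unique}
If $a_0>0$ is sufficiently small, the following statements hold.
\begin{enumerate}
\item Every companion of an entire central leaf of amplitude $a\leq a_0$ is
smooth.
\item Let $\eps,|\alpha|,|t|\leq a_0$. Suppose that $\mathcal P(\eps,\alpha,0)$
has a solution whose dilate by some $R\geq1/a_0$ is a central leaf of amplitude
$a\leq a_0$ in $B_R$. Then $\mathcal P(\eps,\alpha,t)$ has exactly one solution.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider a sequence of counterexamples with $a_0\to0$, and let $\Sigma_i$ be the
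central leaves. In case (1) let $\Sigma_i^+=\Sigma_i^-$ be a singular companion.
In case (2) let $\Sigma_i^+\neq\Sigma_i^-$ be the largest and the smallest
solution, dilated by $R_i$. Here we take $t_i=0$ if uniqueness already fails for
$t=0$. By (A4), $\Sigma_i^\pm$ are then nested with $\Sigma_i$.

Let $s_i\geq2$ be the least number beyond which both $\Sigma_i^\pm$ are
companions of $\Sigma_i$. In case (2) all three surfaces have the limit $Q$ in
Lemma \ref{lem:forced}, so $s_i/R_i\to0$. Dilate by $1/s_i$ and keep the
notation. By Lemma \ref{lem:limits},
\begin{equation}\label{eq:pm}
\Sigma_i^\pm\approx\mu_i(p+\beta^\pm)\quad\text{in }\R^{15}.
\end{equation}

\emph{Step 1: tame points.}
Call a sequence $z_i\in\bar\Sigma_i^+$ \emph{tame} if $r_i=r(z_i)>0$ and if,
within $B(z_i,r_i/2)$ and the domain, both sets $E_i^\pm$ (or both complements)
lie between two sublevel sets $\{F<F(z_i)\pm o(r_i^4)\}$. By (A1) and (A5),
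after a vertical translation and dilation by $1/r_i$, both surfaces then
converge near $z_i$ to the same level set of $F$. The convergence is in $C^2$,
up to the boundary if there is one.

Suppose that at some scale $\Sigma_i^\pm\approx\eps_ih$ with the same $h$, and
that $z_i\to z$. If $r(z)>0$ or $h(z)\neq0$, then $z_i$ is tame by Remark
\ref{rem:squeeze}. Indeed, this is clear if $r(z)>0$. If $r(z)=0$, then
$\eps_i=O(|F(z_i)|)=O(r_i^4)$ and $h$ has oscillation $o(1)$ on $B(z_i,r_i/2)$.

In particular, a sequence with $|z_i|\to\infty$ is tame. At the scale $|z_i|$
both surfaces have the same limit $\pm Q$, by Lemma \ref{lem:limits}(2) or Lemma
\ref{lem:forced}, and $Q(0,y)\neq0$ for $y\neq0$.

\emph{Step 2: a maximum principle.}
Let $d=\dist(\cdot,\Sigma_i^-)$, and let $z'$ denote a point of
$\bar\Sigma_i^-$ nearest to $z$. Along a tame sequence we have $d=o(r)$. If
$d(z_i)>0$, then $z_i'$ is an interior point for large $i$, because the two
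surfaces are $C^1$-close and have the same boundary. Therefore
\begin{equation}\label{eq:dF}
|F(z_i)-F(z_i')|=(1+o(1))\,d\,|\nabla F| .
\end{equation}

We claim that, for large $i$, the function $dr^5$ on $\Sigma_i^+$ does not have
a positive local maximum at $z_i$. Suppose that it does. The Hessian of $d$
annihilates $\nabla d$. Its other eigenvalues are $\kappa_j/(1+d\kappa_j)$,
where $\kappa_j$ are the principal curvatures of $\Sigma_i^-$ at $z_i'$. Also
$|\nabla^{\Sigma_i^+}d|\leq5d/r$ at $z_i$. Since $\sum\kappa_j=0$, Lemma
\ref{lem:F}(2) gives
\[
\Delta_{\Sigma_i^+}d=-d\sum_j\frac{\kappa_j^2}{1+d\kappa_j}+O(d^2/r^3)
\geq-(24+o(1))\,d/r^2 .
\]
On every minimal hypersurface of $\R^{15}$ we have
\[
\Delta r^{-5}\leq-5r^{-7}\big(13-7|\nabla r|^2\big)\leq-30r^{-7}.
\]
At a local maximum of $dr^5$ this gives $\Delta_{\Sigma_i^+}d\leq-30d/r^2$, a
contradiction.

\emph{Step 3: $\beta^+=\beta^-$.}
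Only case (2) needs proof. By Steps 1 and 2 there is $k$ such that, for large
$i$, on $\Sigma_i^+\setminus B_k$ the function $dr^5$ has no positive local
maximum and $dr^3\asymp|F(z)-F(z')|$. Since $d$ vanishes on the common boundary,
the maximum of $dr^5$ on $\bar\Sigma_i^+\setminus B_k$ is attained on
$\partial B_k$. If $\beta^+\neq\beta^-$, then (\ref{eq:pm}) shows that for every
$k'>k$ and large $i$,
\[
dr^5\asymp\mu_i|\beta^+-\beta^-|\,r^2\quad\text{on }
\Sigma_i^+\cap(B_{k'}\setminus B_k),
\]
with constants independent of $k'$. For large $k'$ this is a contradiction.

\emph{Step 4: the crossing.}
Put $q=p+\beta^+$. By Lemma \ref{lem:limits} and the minimality of $s_i$, either
$q_y>0$ on the axis, or $q=\pm Q+\beta^+$ with $\beta^+\neq0$. In both cases $q$
has exactly one zero $z_0$ on the axis, and this zero is simple. After a
reflection we may assume that $q_y(z_0)>0$. By Step 1, every sequence that stays
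away from $z_0$ is tame.

Translate $z_0$ to the origin and dilate by factors that tend to infinity
sufficiently slowly. In the new coordinates $\Sigma_i^\pm\approx b_iy$ for some
$b_i\searrow0$. More precisely, near any sequence that converged to $z_0$ in the
old coordinates, $E_i^\pm$ lie between the sets
\begin{equation}\label{eq:between}
\{F<b_iy\pm o(b_i(1+|z|))\}.
\end{equation}
Let $K>1$ be a large constant, and put
\[
\rho_2=\tfrac12c_0b_i^{1/4},\qquad\rho_1=\rho_2/K,\qquad
Z=\{r<\rho_1,\ |y|<1/2\}.
\]
Such a sequence in $\Sigma_i^+\setminus Z$ satisfies $r^4\geq cb_i(1+|z|)$. This
is clear if $|y|<1/2$ or $r\geq|y|$, and otherwise it follows from
$|F|\geq b_i|y|/2$. By (\ref{eq:between}) the sequence is tame. Thus every
sequence in $\bar\Sigma_i^+\setminus Z$ is tame.

By Lemma \ref{lem:crossing}, the surfaces $\Sigma_i^\pm$ are smooth minimal
graphs $y=u_i^\pm(x)$ in $\{r<2\rho_2,\ |y|\leq1/2\}$, with $|u_i^\pm|\leq1/4$.
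Hence $\Sigma_i^+$ has no singular point for large $i$. This proves (1).

In case (2), Step 2 shows that the maximum $M$ of $dr^5$ on
$\bar\Sigma_i^+\setminus Z$ is attained on the graph of $u_i^+$ over
$\{r=\rho_1\}$. At the points of this graph with $\rho_1\leq r\leq\rho_2$ we have
$d=o(r)$. There (\ref{eq:slope}) gives
\[
|u_i^+-u_i^-|=(1+o(1))\,d\,|\nabla F|/b_i .
\]
The comparison principle for the minimal surface equation on $\{r<\rho_2\}$ now
yields
\[
\frac{M}{Cb_i\rho_1^2}\leq\max_{r=\rho_1}|u_i^+-u_i^-|
\leq\max_{r=\rho_2}|u_i^+-u_i^-|\leq\frac{CM}{b_i\rho_2^2},
\]
where $C$ depends only on $F$. For $K>C$ we get $M=0$ and $u_i^+=u_i^-$. So
$\Sigma_i^+\subset\Sigma_i^-$. Both have the same area, so they coincide. This
contradiction proves (2).
\end{proof}

Relative to $Q$, the linear function $y$ grows as one passes to smaller scales.
We therefore have to tune $\alpha$ in order to obtain central leaves of fixed
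amplitude in arbitrarily large balls. Uniqueness provides the continuity that is
needed for this.

\begin{lemma}[Existence of central leaves]\label{lem:shoot}
Fix a sufficiently small $a_0>0$. For every sufficiently small $\eps>0$ there
are $|\alpha|\leq a_0$ and a solution of $\mathcal P(\eps,\alpha,0)$ whose dilate
by some $R\geq1/a_0$ is a central leaf of amplitude $a\in[a_0/2,a_0]$. As
$\eps\to0$ we have $R\to\infty$, $\alpha\to0$ and $\eps R^4\to\infty$.
\end{lemma}

\begin{proof}
We begin with a criterion for (\ref{eq:model2}). Consider an invariant solution
of $\mathcal P(\eps,\alpha,0)$ with $\eps$ small, dilated by $R\geq\Lambda$.
Suppose that
\begin{equation}\label{eq:criterion}
m(s)\leq\eps_1s^4\ \text{ for }1\leq s\leq R,\qquad
m(\Lambda)>\Lambda^{5/2}m(1)>0 .
\end{equation}
By Lemma \ref{lem:forced} and the choice of $\Lambda$ we have
$m(R)\leq\Lambda^{7/2}m(R/\Lambda)$. Lemma \ref{lem:three} carries this
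inequality inward along the radii $R\Lambda^{-j}$. Its contrapositive carries
$m(\Lambda)>\Lambda^{5/2}m(1)$ outward along the radii $\Lambda^j$. Since $m$ is
monotone, (\ref{eq:model2}) follows.

Put $\alpha_1=a_0^2/4$. Let $I$ be the set of $\alpha\in[-\alpha_1,\alpha_1]$
for which a solution of $\mathcal P(\eps,\alpha,0)$, dilated by some
$R\geq1/a_0$, is a central leaf of amplitude $a\leq a_0$. Dilation by $R$ turns
the equation $F=\eps(Q+\alpha y)$ into $F=\eps R(Q+\alpha R^2y)$. By Lemma
\ref{lem:forced}, $\alpha_1\in I$ for small $\eps$, with $R=2/a_0$ and
$a=\eps R$. For every $\alpha\in I$,
\begin{equation}\label{eq:mR}
m(R)\asymp\eps R^4,\qquad C^{-1}aR^{5/2}\leq m(R)\leq CaR^{7/2}.
\end{equation}
For fixed $\eps$ this bounds $R$ from above and $a$ from below. Hence $I$ is
compact. Let $\alpha_*=\min I$, with corresponding solution $\Sigma$ and
parameters $R$ and $a$.

Let $\eps\to0$ along any sequence. If $R\to\infty$, then Lemma \ref{lem:forced}
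and the lower bound in (\ref{eq:model2}) force $\alpha_*\to0$. If $R$ stays
bounded, then Lemma \ref{lem:forced} and (\ref{eq:model1}) give
$\alpha_*R^2\geq0.9$ eventually. In both cases, for small $\eps$,
\begin{equation}\label{eq:interior}
\alpha_*>-\alpha_1,\qquad R\geq3/(2a_0).
\end{equation}

Suppose that $a<a_0/2$. By Theorem \ref{thm:unique}, $\Sigma$ is the only
solution of $\mathcal P(\eps,\alpha_*,0)$. The map $z\mapsto-z$ preserves
$\Gamma$, so $\Sigma=-\Sigma$. For central leaves with this symmetry the
polynomial $p$ of Lemma \ref{lem:limits} is odd in $y$, so it is a combination
of $Q$ and $y$. A dilation makes the two coefficients equal. We conclude the
following by compactness, provided that $a_0$ was chosen small enough,
independently of $\eps$. There are $R'\in(0.9R,1.1R)$ and $a'\in(a/2,2a)$ such
that $R'\Sigma$ satisfies
\[
|F-a'(Q+y)|\leq\delta a'/2\ \text{ in }B_{2\Lambda}
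\]
and is as close to $\CC\times\R$ in this ball as we wish. By (\ref{eq:model2})
it also satisfies $m(s)\leq Ca_0s^{7/2}$ for $1\leq s\leq R'$.

As $\alpha\nearrow\alpha_*$, the largest solutions of
$\mathcal P(\eps,\alpha,0)$ converge to $\Sigma$, by uniqueness. On all of them
$\sup|F|\asymp\eps$. Recall that $\sup_{B_s}|Q+y|=s^3+s$ and $\Lambda\geq16$.
For $\alpha$ close to $\alpha_*$, their dilates by $R'$ therefore satisfy
(\ref{eq:model1}) with amplitude $a'<a_0$, as well as (\ref{eq:criterion}). By
(\ref{eq:interior}) these $\alpha$ belong to $I$. This contradicts the
minimality of $\alpha_*$.

Hence $a\geq a_0/2$. Now (\ref{eq:mR}) shows that $R\to\infty$ and
$\eps R^4\to\infty$ as $\eps\to0$, and we have seen that then $\alpha_*\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $a_0$ as above and let $\eps_j\searrow0$. Take $\alpha_j$ and $R_j$ from
Lemma \ref{lem:shoot}. For $|t|\leq a_0$ let $\Sigma_{j,t}=\partial E_{j,t}$ be
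the unique solution of $\mathcal P(\eps_j,\alpha_j,t)$, dilated by $R_j$. By
uniqueness and (A4), these sets are invariant, increase with $t$, and depend
continuously on $t$. Along a subsequence, $\Sigma_{j,0}$ converges to an entire
central leaf $\Sigma_0$ of amplitude at most $a_0$.

\emph{There are no gaps.}
Let $z\in\R^{15}$. Since $\eps_jR_j^4\to\infty$, Lemma \ref{lem:forced} and
Remark \ref{rem:squeeze} show that, for large $j$, the point $z$ is interior to
$E_{j,a_0}$ and exterior to $E_{j,-a_0}$. By continuity $z\in\Sigma_{j,t}$ for
some $t$. Apply this to a countable dense set of points and pass to a diagonal
subsequence. We obtain a nested family of entire minimizers. Let $\mathcal F$
consist of these, of $\Sigma_0$, and of all their non-empty limits. Then
$\mathcal F$ is nested, closed under non-empty limits, and covers $\R^{15}$. By
(A3) its members are connected and pairwise disjoint.

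\emph{The leaves are smooth.}
Every $\Sigma\in\mathcal F$ is a subsequential limit of surfaces
$\Sigma_{j,t_j}$, which therefore meet a fixed ball. We have $t_j\to0$.
Otherwise Lemma \ref{lem:forced} would give $|F|\geq c\eps_jR_j^4\to\infty$ on
their intersection with that ball. So $\Sigma_{j,t_j}$ is a companion of
$\Sigma_{j,0}$ beyond a least number $s_j=o(R_j)$. If $s_j\to\infty$, then Lemma
\ref{lem:limits}(1) would give $|F|\geq c\,m_j(s_j)\to\infty$ on the same
intersection. So $s_j$ is bounded and $\Sigma$ is a companion of $\Sigma_0$. By
Theorem \ref{thm:unique}, $\Sigma$ is smooth.

If $z_k\to z$, then by (A1) the member of $\mathcal F$ through $z_k$ converges
smoothly to the member through $z$. Near $z$ the members of $\mathcal F$ are
thus ordered graphs over a common disc. By the Harnack inequality, the
difference of two of these graphs is comparable to its value at the center. This
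gives bi-Lipschitz foliation charts.

\emph{No leaf is a graph.}
Let $\Sigma\in\mathcal F$. By Lemma \ref{lem:limits}(2) there are
$s_i\to\infty$ with $s_i^{-1}\Sigma\approx\pm\mu_iQ$. By Lemma
\ref{lem:harmonic} this holds in $C^1$ away from the axis. Let
$w=(v,c)\in\R^{14}\times\R$ be non-zero.

Suppose that $v\neq0$. The normal $N$ of $\CC$ is $G$-equivariant, and $G$ acts
irreducibly. Hence $N$ has mean zero on $\CC\cap S^{13}$, and its values span
$\R^{14}$. So $N\cdot v$ takes both signs on $\CC$, and $\nu\cdot w$ takes both
signs on $\Sigma$.

Suppose that $v=0$. Since $F$ does not depend on $y$, on $s_i^{-1}\Sigma$ and
away from the axis we have
\[
-(\nu\cdot e)(\nu\cdot\nabla F)=e\cdot\nabla^{s_i^{-1}\Sigma}F
=\pm\mu_i\big(3y^2-\tfrac37r^2+o(1)\big).
\]
The factor $\nu\cdot\nabla F$ has a fixed sign, and the right side takes both
signs. Hence so does $\nu\cdot e$.
\end{proof}

\appendix

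\section{Facts from geometric measure theory}\label{sec:gmt}

We identify a set of least perimeter with its measure theoretic interior, and
its boundary with the support of its perimeter measure. General references are
\cite{Giusti} and \cite{SimonGMT}.

\smallskip\noindent (A1)
Every sequence of minimizers in an open set has a subsequence that converges to
a minimizer. The sets converge in $L^1_{\mathrm{loc}}$, and the boundaries
converge as varifolds and locally in the Hausdorff sense. Near a regular point
of the limit the convergence is smooth and of multiplicity one \cite{Allard}. By
the constancy theorem, a minimizer contained in a level set of $F$ contains each
component of the regular part of that level set, in the open set, which it
meets.

\smallskip\noindent (A2)
If a minimizer lies locally on one side of a $C^2$ hypersurface and touches it,
then the point of contact is regular. Indeed, its tangent cones there lie in a
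half-space, so they are hyperplanes.

\smallskip\noindent (A3)
The regular set of an entire minimizer is connected \cite{BG}. Together with the
strict maximum principle \cite{SimonMax}, this shows that two nested entire
minimizers are either disjoint or equal.

\smallskip\noindent (A4)
Let $D\subset\partial B_1$ be open with $C^2$ boundary $\Gamma$. A solution of
the Plateau problem with data $D$ is a set $E\subset B_1$ of least perimeter in
$B_1$ among the sets with trace $D$. We also call
$\Sigma=\partial E\cap B_1$ a solution. Since $B_1$ is strictly convex,
solutions exist, $\bar\Sigma\cap\partial B_1=\Gamma$, and $\Sigma$ minimizes
area among all integral currents with boundary $\Gamma$. In particular $\Sigma$
is a minimizer in every ball of $\R^{15}$ disjoint from $\Gamma$. If the data
converge, with boundaries converging in $C^2$, then solutions subconverge to a
solution.

If $E$ and $E'$ are solutions with data $D\subset D'$, then $E\cap E'$ and
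$E\cup E'$ are solutions with data $D$ and $D'$. Hence there are a largest and a
smallest solution. Also $E\subset E'$ whenever one of the two problems has only
one solution.

\smallskip\noindent (A5)
Suppose that area minimizing currents converge to a minimal hypersurface with
boundary, of class $C^2$ and of multiplicity one. Suppose also that their
boundaries are multiplicity one submanifolds that converge in $C^2$ and are
bounded in $C^{2,1/4}$. Then the currents converge locally in $C^2$ up to the
boundary. This follows from Allard's boundary regularity theorem
\cite{AllardBdry} and Schauder estimates.

\section{Remark on the dimension}\label{sec:dim}

The construction needs a harmonic polynomial $h$ of degree less than the degree
of $F$, such that $h_y$ is positive on the axis but changes sign elsewhere. The
degree of $h$ must then be at least three. For the area minimizing cones over
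products of two spheres, the corresponding function $F$ has degree at most
three, with equality only in $\R^8$. This is why we work with Cartan's cone in
$\R^{14}$. We make no claim that the dimension $15$ is optimal.

\end{document}
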